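\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\lra}{\longrightarrow}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}

\title[Adams operations and exponents of the classical groups]
{Adams operations on loop spaces and\\ exponents of the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Power maps on the iterated loop spaces of the classical Lie groups are
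studied. For an odd prime $p$ and a classical group $G$ with Coxeter
number $h$, the order at $p$ of the identity map of $\Omega^kG$,
$k\geq 2h$, is shown to be exactly the $p$--part of $p^{h-1}(h-1)!$.
This extends the exponent theorem of Cohen, Moore and Neisendorfer from
spheres to the classical groups, and replaces the quadratic upper bounds
for their homotopy exponents by linear ones. Linear bounds are also
obtained at the prime $2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The exponent problem of unstable homotopy theory asks how large the
torsion in the homotopy groups of a given space can be. For a prime $p$,
let $\exp_p(X)$ be the least $e$ such that $p^e$ annihilates the
$p$--torsion in $\pi_*(X)$. Upper bounds are usually found by proving that a
power map on an iterated loop space of $X$ is null homotopic. The model is
the theorem of Cohen, Moore and Neisendorfer \cite{CMN,Nei}: for $p$ odd,
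the $p^m$--th power map on $\Omega^{2m}S^{2m+1}$ factors through the circle.
With the elements constructed by Gray \cite{Gray}, it gives
$\exp_p(S^{2m+1})=m$.

Grbi\'c and Wu \cite{GW1,GW2}, building on work of Cohen, calculate power
maps inside groups of natural transformations of loop spaces. Their target
is Barratt's conjecture, which predicts a similar theorem for double
suspensions whose identity map has finite order. Counterexamples to that
conjecture have now appeared \cite{X1,X2,X3}. We keep their question, the
order of the identity map of an iterated loop space, and their plan of
expressing a power map through simpler natural transformations. We apply the
plan to the classical Lie groups, where the transformations are polynomials
in an unstable Adams operation, and find the order exactly at every odd
prime.

All spaces are completed at $p$, and $\nu$ is the $p$--adic valuation. By a
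\emph{classical group} we mean $\SU(n)$ with $n\geq2$, $\Sp(n)$ with
$n\geq1$, or $\Spin(2n+1)$ or $\Spin(2n+2)$ with $n\geq2$. Its Coxeter
number $h$ is $n$ in the first case and $2n$ in the other three.

\begin{thmA}
Let $p$ be odd, let $G$ be a classical group with Coxeter number $h$, and put
\[
e=h-1+\nu\bigl((h-1)!\bigr).
\]
\begin{enumerate}
\item The $p^e$--th power map on $\Omega^{2h-2}G$ factors through $S^1$ up to
homotopy. In particular, it is null homotopic on $\Omega^kG$ for $k\geq2h$.
\item There is no $k$ for which the $p^{e-1}$--th power map is null homotopic
on the base point component of $\Omega^kG$.
\item $\exp_p(G)\leq e$.
\end{enumerate}
\end{thmA}

The exponents of Lie groups have been approached from two sides. Lower
bounds come from $v_1$--periodic homotopy groups. Starting from the
calculations of Davis \cite{Davis}, Davis and Sun \cite{DS} found, at every
prime, a lower bound for $\exp_p(\SU(n))$ which is linear in $n$. Upper bounds
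were obtained by Theriault \cite{Th04,Th07} for groups of low rank, and by
Davis and Theriault \cite{DT} in general at odd primes. For $\SU(n)$ they
proved part (3) when $n$ is at most about $p^2$. For larger $n$ their bound is
quadratic in $n$, and to our knowledge it has not been improved. Part (3) and
\cite{DS} together give, for all $n$ and all odd $p$,
\begin{equation}\label{eq:twosided}
n-1+\nu\bigl(\lfloor n/p\rfloor!\bigr)\ \leq\ \exp_p(\SU(n))\ \leq\
n-1+\nu\bigl((n-1)!\bigr).
\end{equation}
The two sides are asymptotic to $n\bigl(1+\frac1{p(p-1)}\bigr)$ and
$n\bigl(1+\frac1{p-1}\bigr)$.

The upper bound rests on a comparison with a product of spheres. Serre
\cite{Serre} showed that $\SU(n)$ is such a product when $p\geq n$. The next
theorem measures how far this fails at the smaller odd primes.

\begin{thmB}
Let $p$ be odd and $n\geq 2$. Put $T=\lfloor (n-2)/(p-1)\rfloor$ and
\[
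f=\nu\bigl((n-1)!\bigr)+T+\nu(T!),\qquad\text{so that}\qquad
f<\frac{2p-1}{(p-1)^2}\,n .
\]
Then the $p^f$--th power map on $\Omega\SU(n)$ is homotopic to a composite
\[
\Omega\SU(n)\lra\prod_{i=2}^n\Omega S^{2i-1}\lra\Omega\SU(n).
\]
No such factorization exists with $f$ replaced by an integer smaller than
$\nu((n-1)!)$.
\end{thmB}

At the prime $2$ the exponents of the spheres themselves are not known, but
the growth is again linear.

\begin{thmC}
Let $p=2$.
\begin{enumerate}
\item If $G$ is $\SU(n)$ or $\Sp(n)$, then the $2^{4h}$--th power map on
$\Omega^{2h}G$ is null homotopic, and $\exp_2(G)\leq4h$.
\item For $n\geq3$, the $2^{21n}$--th power map on $\Omega^{2n}\SO(n)$ is null
homotopic.
\end{enumerate}
\end{thmC}

We now describe the method. The group $\SU(n)$ is built from the spheres
$S^3,S^5,\ldots,S^{2n-1}$ by fibrations, and there are maps
$S^{2i-1}\to\SU(i)$ which have degree $(i-1)!$ on the last sphere. Using such
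maps to bound exponents is Theriault's idea \cite{Th04,Th07}. If the spheres
are removed one at a time, the degrees multiply, and a quadratic bound
results. We treat all the spheres at once. An Adams operation acts on them
with different eigenvalues, so Lagrange interpolation writes a power map as a
\emph{sum} of maps, each factoring through a single sphere
(Theorem~\ref{thm:sum}). The product of the degrees is then replaced by a
maximum. Adams operations were used by Wilkerson \cite{Wil} to split Lie groups
according to their eigenvalues modulo $p$. Here we also separate eigenvalues
which are congruent modulo $p$, and keep track of the denominators.

Some questions are left open. Theorem A determines the order of the identity
map, but not the exact value of $\exp_p(G)$. By part (2), the upper bound in
\eqref{eq:twosided} cannot be lowered by any null homotopy of a power map. The
constants in Theorem C are not claimed to be sharp, and the exceptional groups
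are not treated.

The sections are arranged in the following way. Section~\ref{sec:res} collects
the facts about spheres and classical groups that are used later.
Section~\ref{sec:poly} proves the formula for power maps.
Section~\ref{sec:unitary} applies it to the unitary groups at odd primes.
Section~\ref{sec:lower} gives the lower bound and completes the proofs of
Theorems A and B. Section~\ref{sec:two} proves Theorem C.

\section{Weighted resolutions and their examples}\label{sec:res}

Let $R=\Z_{(p)}$. The number of loops $k$ is always at least $1$, and at least
$2$ when $p=2$. Let $Y$ be a $p$--complete $H$--space of finite type or an odd
sphere; if $k\geq 2$, even spheres are allowed too. For any pointed complex
$K$, the set $[K,\Omega^kY]$ is an abelian group. It is an $R$--module, since
the power maps of degree prime to $p$ are equivalences. For $N\in R$ we write
$N$ also for the corresponding power map on $\Omega^kY$. Every $k$--fold loop
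map induces a homomorphism of $R$--modules.

The self-map of a sphere of degree $\lambda$ is denoted by $[\lambda]$. Call a
positive integer $\lambda$ \emph{admissible} if $p$ is odd, or if $p=2$ and
$\lambda\equiv0,1 \pmod 4$. The following lemma is classical; compare
\cite{Cohen}.

\begin{lem}\label{lem:degree}
If $m$ is odd and $\lambda$ is admissible, then $[\lambda]$ induces
multiplication by $\lambda$ on $[K,\Omega^kS^m]$.
\end{lem}

\begin{proof}
For $p$ odd, $S^m$ is an $H$--space and $[\lambda]$ is a $\lambda$--th power map
for its multiplication. This multiplication and the loop coordinates define the
same group structure, which proves the claim.

Let $p=2$ and let $x\in[\Sigma^kK,S^m]$. For $a,b\in\pi_m(Y)$ the
Hilton--Milnor theorem gives
\[
(a+b)\circ x=a\circ x+b\circ x+[a,b]\circ H(x)+\cdots,
\]
where $H(x)$ is the second Hilton--Hopf invariant and the omitted terms factor
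through longer Whitehead products in $a$ and $b$. Put
$w=[\iota,\iota]\in\pi_{2m-1}(S^m)$. As $m$ is odd, $2w=0$ and all longer
Whitehead products in $\iota$ vanish. Hence
\[
[2]\circ x=2x+w\circ H(x),\qquad [4]\circ x=2\,([2]\circ x),\qquad
[\lambda+4]\circ x=[\lambda]\circ x+[4]\circ x .
\]
The same formula, applied to $(w+w)\circ H(x)=0$, shows that
$2\,(w\circ H(x))=0$. So $[4]\circ x=4x$, and the lemma follows by induction on
$\lambda$.
\end{proof}

We need the exponent theorems for spheres in the following form. Part (1) is
proved in \cite{CMN} for $p\geq5$ and in \cite{Nei} for $p=3$. Part (2) is
James's theorem \cite{James}; for its version at the level of spaces see
\cite{Cohen,Th11}.

\begin{thm}\label{thm:spheres}
Let $m\geq 0$.
\begin{enumerate}
\item If $p$ is odd, the $p^m$--th power map on $\Omega^{2m}S^{2m+1}$ factors
through $S^1$ up to homotopy. Hence $p^m$ annihilates $[K,\Omega^kS^{2m+1}]$ for
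$k\geq2m+2$.
\item If $p=2$, then $4^m$ annihilates $[K,\Omega^kS^{2m+1}]$ for $k\geq2m+2$.
\end{enumerate}
\end{thm}

\begin{defn}\label{def:weighted}
A \emph{weighted resolution} of $X$ is a sequence of homotopy fibrations
\[
X_{t-1}\stackrel{j_t}{\lra}X_t\stackrel{q_t}{\lra}S_t,\qquad 1\leq t\leq r,
\]
in which $X_0=*$, $X_r=X$, each $X_t$ is a connected $p$--complete $H$--space of
finite type and each $S_t$ is a sphere, together with self-maps $\psi$ of the
spaces $X_t$ and admissible integers $\lambda_t$ such that
\[
\psi\circ j_t\simeq j_t\circ\psi,\qquad q_t\circ\psi\simeq[\lambda_t]\circ q_t .
\]
The $\lambda_t$ are the \emph{weights}. A \emph{characteristic map} of degree
$d_t$, where $d_t$ is admissible, is a map $c_t\colon S_t\to X_t$ such that
\[
q_t\circ c_t\simeq[d_t],\qquad \psi\circ c_t\simeq c_t\circ[\lambda_t].
\]
We write $\bar\jmath_t\colon X_t\to X$ for the composite of the maps $j_s$ with
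$s>t$, and put $\bar c_t=\bar\jmath_t\circ c_t$.
\end{defn}

From now on we fix a prime $\ell\neq p$. If $p$ is odd, $\ell$ is a primitive
root modulo $p^2$. If $p=2$, then $\ell=5$. The orthogonal groups in the next two
statements are only needed, and only considered, for $p=2$.

\begin{thm}[Sullivan \cite{Sul}, Friedlander \cite{Fr82}]\label{thm:adams}
For $G=\SU(i)$, $\Sp(i)$ or $\SO(i)$ there is a self-map $\psi^\ell$ of the
$p$--completion of $BG$ which acts on $H^{2j}(BG;\Z_p)\otimes\Q$ as
multiplication by $\ell^j$. Within each family, these maps commute up to homotopy
with the maps induced by the standard inclusions.
\end{thm}

Recall that $\psi^\ell$ is induced by the Frobenius endomorphism of the
corresponding split group over $\F_\ell$. The compatibility holds because the
inclusions are defined over $\F_\ell$. In the orthogonal case one uses the forms
$x_1^2+\cdots+x_i^2$, which are split over $\F_5$.

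\begin{proposition}\label{prop:examples}
The classical fibrations give the following weighted resolutions.
\begin{enumerate}
\item $\SU(n)$ has a resolution with spheres $S^{2i-1}$ and weights $\ell^i$, for
$2\leq i\leq n$. For every admissible multiple of $(i-1)!$ there is a
characteristic map of that degree on $S^{2i-1}$.
\item $\Sp(n)$ has a resolution with spheres $S^{4i-1}$ and weights $\ell^{2i}$,
for $1\leq i\leq n$. There is a characteristic map of degree $4\,(2i-1)!$ on
$S^{4i-1}$.
\item For $p=2$, $\SO(n)$ has a resolution with spheres $S^t$ and weights
$\ell^{\lceil t/2\rceil}$, for $1\leq t\leq n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_{t-1}\subset X_t$ be two consecutive groups in one of the families. There
is a fibration sequence
\[
X_{t-1}\lra X_t\lra S_t\lra BX_{t-1}\lra BX_t ,
\]
which is preserved by $p$--completion. By Theorem~\ref{thm:adams}, $\psi^\ell$
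extends to a self-map of this sequence which is $\psi=\Omega\psi^\ell$ on the two
groups. We compute its degree on $S_t$. If $S_t=S^{2j-1}$, the fundamental class
transgresses to the Euler class in $H^{2j}(BX_t)$, which is rationally nonzero. If
$S_t=S^{2j}$, the Euler class of $B\SO(2j)$ restricts to twice the fundamental
class. In both cases the degree is $\ell^j$. This gives the weights.

The group $\pi_{2i-1}(\SU(i))$ is infinite cyclic before completion, and a
generator projects to a map of degree $\pm(i-1)!$ on $S^{2i-1}$ \cite{Bott}.
Likewise $\pi_{4i-1}(\Sp(i))$ is infinite cyclic, and a generator projects to a map
of degree $\pm(2i-1)!$ or $\pm2\,(2i-1)!$ \cite{Har63}. Let $c_t$ be the multiple
of the generator which has the required degree $d_t$. Both $\psi\circ c_t$ and
$c_t\circ[\lambda_t]$ project to $[\lambda_td_t]$. Since $q_t$ is injective on this
homotopy group, they are homotopic.
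\end{proof}

The differences of the weights are governed by the function
\[
\omega(m)=\nu\Bigl(\prod_{j=1}^m(\ell^j-1)\Bigr),\qquad m\geq0 .
\]

\begin{lem}\label{lem:omega}\
\begin{enumerate}
\item If $p$ is odd, then $\omega(m)=T+\nu(T!)$ with $T=\lfloor m/(p-1)\rfloor$.
Consequently $\omega(a)+\omega(b)\leq\omega(a+b)$, and
$\omega(m)\leq mp/(p-1)^2$. In particular $\omega(m)\leq m-1$ for $m\geq1$.
\item If $p=2$, then $\omega(m)=2m+\nu(m!)\leq3m$.
\end{enumerate}
\end{lem}

\begin{proof}
For $p$ odd, $\nu(\ell^j-1)$ is $1+\nu(j)$ if $p-1$ divides $j$, and $0$ otherwise.
This gives the formula. The first inequality holds because $T!\,T'!$ divides
$(T+T')!$, and the second because $\nu(T!)\leq T/(p-1)$. Finally
$p/(p-1)^2\leq3/4$. For $p=2$ use $\nu(5^j-1)=2+\nu(j)$.
\end{proof}

\section{Polynomial algebras and natural transformations of loop spaces}
\label{sec:poly}

In this section $X$ has a weighted resolution in which all the spheres are odd
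dimensional, the weights $\lambda_1,\ldots,\lambda_r$ are distinct, and each sphere
has a characteristic map $c_t$ of degree $d_t$. Fix $k$ and a pointed complex $K$,
and put
\[
A_t=[K,\Omega^kX_t],\qquad B_t=[K,\Omega^kS_t].
\]
A map of spaces and the homomorphism it induces on these groups are denoted by the
same letter. The operator $\psi$ makes $A_t$ a module over the polynomial algebra
$R[x]$, and there is an exact sequence
\begin{equation}\label{eq:exact}
A_{t-1}\stackrel{j_t}{\lra}A_t\stackrel{q_t}{\lra}B_t .
\end{equation}
By Definition~\ref{def:weighted} and Lemma~\ref{lem:degree},
\begin{equation}\label{eq:relations}
\psi j_t=j_t\psi,\qquad q_t\psi=\lambda_tq_t,\qquad
\psi c_t=\lambda_tc_t,\qquad q_tc_t=d_t .
\end{equation}
Define
\[
\chi_t(x)=\prod_{s\leq t}(x-\lambda_s),\qquad
\alpha_t=\prod_{s<t}(\lambda_t-\lambda_s),\qquad
\beta_t=\prod_{s>t}(\lambda_t-\lambda_s),
\]
with empty products equal to $1$.

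\begin{lem}\label{lem:annihilate}
For $1\leq t\leq r$ the following hold.
\begin{enumerate}
\item $(\psi-\lambda_t)A_t\subseteq j_tA_{t-1}$.
\item $\chi_t(\psi)A_t=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:relations}, $q_t(\psi-\lambda_t)=0$, so (1) follows from
\eqref{eq:exact}. Then $\chi_t(\psi)A_t\subseteq j_t\chi_{t-1}(\psi)A_{t-1}$, and (2)
follows by induction from $A_0=0$.
\end{proof}

The next lemma identifies a multiple of the operator $\chi_{t-1}(\psi)$ on $A_t$
with a map through the last sphere.

\begin{lem}\label{lem:top}
For every $y\in A_t$,
\[
d_t\,\chi_{t-1}(\psi)\,y=\alpha_t\,c_tq_ty .
\]
\end{lem}

\begin{proof}
The element $d_ty-c_tq_ty$ lies in the kernel of $q_t$, hence in $j_tA_{t-1}$. By
Lemma~\ref{lem:annihilate} it is annihilated by $\chi_{t-1}(\psi)$. On the image of
$c_t$ the operator $\psi$ is multiplication by $\lambda_t$, so $\chi_{t-1}(\psi)$ is
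multiplication by $\chi_{t-1}(\lambda_t)=\alpha_t$.
\end{proof}

\begin{thm}\label{thm:sum}
There are maps $g_t\colon\Omega^kX\to\Omega^kS_t$, with $g_r=\Omega^kq_r$, which have
the following property. If $N$ is an integer such that
\begin{equation}\label{eq:integral}
\nu(N)\geq\nu(d_t\alpha_t\beta_t)\qquad\text{for }1\leq t\leq r,
\end{equation}
then the $N$--th power map on $\Omega^kX$ is homotopic to the sum over $t$ of the
composites
\[
\Omega^kX\xrightarrow{\ g_t\ }\Omega^kS_t\xrightarrow{\ N/d_t\beta_t\ }
\Omega^kS_t\xrightarrow{\ \Omega^k\bar c_t\ }\Omega^kX .
\]
\end{thm}

\begin{proof}
Take $K=\Omega^kX$ and let $u\in A_r$ be the class of the identity map. Put $y_r=u$.
By Lemma~\ref{lem:annihilate}(1) we can choose successively $y_{t-1}\in A_{t-1}$ with
$j_ty_{t-1}=(\psi-\lambda_t)y_t$. Then
\[
\bar\jmath_ty_t=\prod_{s>t}(\psi-\lambda_s)\,u .
\]
Define $g_t=q_ty_t\in B_t$, and let $P_t(x)=\prod_{s\neq t}(x-\lambda_s)$. By
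Lemma~\ref{lem:top},
\begin{equation}\label{eq:projector}
d_tP_t(\psi)\,u=\bar\jmath_t\bigl(d_t\chi_{t-1}(\psi)y_t\bigr)=\alpha_t\,\bar c_tg_t .
\end{equation}
Since $P_t(\lambda_t)=\alpha_t\beta_t$, Lagrange interpolation of the constant
polynomial $N$ gives
\[
N=\sum_{t=1}^r\frac{N}{d_t\alpha_t\beta_t}\;d_tP_t(x).
\]
By \eqref{eq:integral} all the fractions lie in $R$, so this identity can be applied
to $u$. Using \eqref{eq:projector} we obtain
\[
Nu=\sum_{t=1}^r\frac{N}{d_t\beta_t}\;\bar c_tg_t ,
\]
which is the statement of the theorem.
\end{proof}

\begin{rem}
The number $\alpha_t$ occurs in the hypothesis \eqref{eq:integral} but has cancelled
from the conclusion. This cancellation is what makes the bound of the next section
sharp.
\end{rem}

\section{Power maps on the loop spaces of the unitary groups}\label{sec:unitary}

Let $p$ be odd and $n\geq2$. We use the resolution of $\SU(n)$ in
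Proposition~\ref{prop:examples}(1), indexed by $i=2,\ldots,n$, with $d_i=(i-1)!$. As
$\ell$ is a unit in $R$,
\begin{equation}\label{eq:valuations}
\nu(\alpha_i)=\omega(i-2),\qquad\nu(\beta_i)=\omega(n-i).
\end{equation}
By Lemma~\ref{lem:omega}, condition \eqref{eq:integral} is therefore satisfied
whenever
\begin{equation}\label{eq:enough}
\nu(N)\geq\nu\bigl((n-1)!\bigr)+\omega(n-2).
\end{equation}

\begin{proposition}\label{prop:isogeny}
Let $f=\nu((n-1)!)+\omega(n-2)$, and let
$c\colon\prod_{i=2}^nS^{2i-1}\to\SU(n)$ be the product of the maps $\bar c_i$. Then
the $p^f$--th power map on $\Omega\SU(n)$ factors through $\Omega c$ up to homotopy.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:sum} with $k=1$ and $N=p^f$. The group structure on
$[K,\Omega\SU(n)]$ is also the one induced by the multiplication of $\SU(n)$. So the
sum in the theorem is the composite of $\Omega c$ with the map whose components are
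$(N/d_i\beta_i)\,g_i$.
\end{proof}

After enough looping, all the summands but one disappear.

\begin{proposition}\label{prop:last}
Let $k\geq2n-2$. The $p^{n-2}(n-1)!$--th power map on $\Omega^k\SU(n)$ is homotopic to
the composite
\[
\Omega^k\SU(n)\xrightarrow{\ \Omega^kq_n\ }\Omega^kS^{2n-1}\xrightarrow{\ p^{n-2}\ }
\Omega^kS^{2n-1}\xrightarrow{\ \Omega^kc_n\ }\Omega^k\SU(n).
\]
\end{proposition}

\begin{proof}
Put $N=p^{n-2}(n-1)!$. Since $\omega(n-2)\leq n-2$, condition \eqref{eq:enough} holds
and Theorem~\ref{thm:sum} applies. Let $i<n$. By \eqref{eq:valuations} and
Lemma~\ref{lem:omega},
\[
\nu(N/d_i\beta_i)\geq n-2-\omega(n-i)\geq n-2-(n-i-1)=i-1 .
\]
Also $k\geq2i$. By Theorem~\ref{thm:spheres}(1) with $m=i-1$, the $i$--th summand is
null homotopic. For $i=n$ we have $g_n=\Omega^kq_n$, $\beta_n=1$ and $N/d_n=p^{n-2}$, so
the remaining summand is the stated composite.
\end{proof}

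\begin{thm}\label{thm:upper}
Let $X$ be a homotopy retract of $\SU(n)$, and let $e=n-1+\nu((n-1)!)$. Then the
$p^e$--th power map on $\Omega^{2n-2}X$ factors through $S^1$ up to homotopy, and
$\exp_p(X)\leq e$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:last}, the $p^{n-1}(n-1)!$--th power map on
$\Omega^{2n-2}\SU(n)$ factors through the $p^{n-1}$--th power map on
$\Omega^{2n-2}S^{2n-1}$. The latter factors through $S^1$ by
Theorem~\ref{thm:spheres}(1). The integers $p^{n-1}(n-1)!$ and $p^e$ differ by a unit of
$R$, so the first claim holds for $\SU(n)$. It passes to retracts because loop maps
commute with power maps.

Since $\Omega^2S^1$ is contractible, $p^e$ annihilates $\pi_t(X)$ for $t\geq2n$. For
$t<2n$ the group $\pi_t(\SU(n))$ is torsion free by Bott periodicity, and so is its
summand $\pi_t(X)$.
\end{proof}

\section{A lower bound for the order of the identity}\label{sec:lower}

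The prime $p$ is still odd. To see that Theorem~\ref{thm:upper} is sharp we use the
$v_1$--stabilization functor $\Phi$ from pointed spaces to spectra. It preserves
homotopies and finite products, satisfies $\Phi\Omega\simeq\Sigma^{-1}\Phi$, and is
unaffected by the $p$--completion of a simply connected space. Its value on Lie groups
is known.

\begin{thm}[Bousfield \cite{Bou}]\label{thm:bousfield}
Let $G$ be a simply connected compact Lie group, and let $M\subset K^1(G;\Z_p)$ be the
module of primitives. Then the $\Z/2$--graded group $K^*(\Phi G;\Z_p)$ is isomorphic to
$M/\psi^pM$. Here $\psi^p$ is normalized to act on $K^1(S^{2m+1};\Z_p)$ as
multiplication by $p^m$.
\end{thm}

\begin{proposition}\label{prop:lowerSU}
If the $p^a$--th power map on $\Omega^k\SU(n)$ is null homotopic for some $k$, then
$a\geq n-1+\nu((n-1)!)$.
\end{proposition}

\begin{proof}
As $\Phi$ preserves products, it takes the loop multiplication to the addition of
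spectra, and the power map to multiplication by $p^a$. So $p^a$ annihilates the
identity of $\Phi\SU(n)$. By Theorem~\ref{thm:bousfield}, $p^aM\subseteq\psi^pM$.

Restriction along the reflection map $\Sigma\CP^{n-1}\to\SU(n)$ identifies $M$ with
\[
\widetilde K^0(\CP^{n-1};\Z_p)=z\,\Z_p[z]/(z^n),
\]
and $\psi^p$ with the substitution $z\mapsto(1+z)^p-1$. On $M\otimes\Q$ this
substitution is invertible, with inverse $z\mapsto(1+z)^{1/p}-1$. Hence
$p^az\in\psi^pM$ implies that $p^a\bigl((1+z)^{1/p}-1\bigr)$ has coefficients in $\Z_p$
modulo $z^n$. The coefficient of $z^{n-1}$ is
\[
p^a\binom{1/p}{n-1}=\frac{p^a}{p^{n-1}(n-1)!}\prod_{j=0}^{n-2}(1-jp),
\]
and the last product is a unit. The inequality follows.
\end{proof}

Proposition~\ref{prop:last} shows that the whole order is carried by the top generator.

\begin{thm}\label{thm:lower}
Let $X$ be a homotopy retract of $\SU(n)$ with $\pi_{2n-1}(X)\neq0$, and let
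$e=n-1+\nu((n-1)!)$. Then there is no $k$ for which the $p^{e-1}$--th power map is null
homotopic on the base point component of $\Omega^kX$.
\end{thm}

\begin{proof}
Suppose that there is such a $k$. After looping further, we may assume that $k\geq2n$
and that the power map is null homotopic on the whole of $\Omega^kX$. Put
$N=p^{n-2}(n-1)!$, so that $\nu(N)=e-1$.

Let $\sigma\colon X\to\SU(n)$ and $\rho\colon\SU(n)\to X$ satisfy
$\rho\circ\sigma\simeq1$. The map $\sigma\circ\rho$ induces a nonzero idempotent of
$\pi_{2n-1}(\SU(n))=\Z_p$, which must be the identity. Thus
$\sigma\circ\rho\circ c_n\simeq c_n$. By Proposition~\ref{prop:last} the $N$--th power
map on $\Omega^k\SU(n)$ factors through $\Omega^kc_n$, and therefore
\[
N\simeq\Omega^k\sigma\circ\Omega^k\rho\circ N\simeq
\Omega^k\sigma\circ N\circ\Omega^k\rho\simeq * .
\]
This contradicts Proposition~\ref{prop:lowerSU}.
\end{proof}

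\begin{proof}[Proof of Theorem A]
At an odd prime there are homotopy equivalences \cite{Har61,Fr75}
\begin{gather*}
\SU(2n)\simeq\Sp(n)\times\SU(2n)/\Sp(n),\qquad \Spin(2n+1)\simeq\Sp(n),\\
\Spin(2n+2)\simeq\Spin(2n+1)\times S^{2n+1}.
\end{gather*}
So if $G$ is $\SU(n)$, $\Sp(n)$ or $\Spin(2n+1)$, then $G$ is a retract of $\SU(h)$ and
$\pi_{2h-1}(G)\neq0$. All three statements follow from Theorems~\ref{thm:upper}
and~\ref{thm:lower}.

Let $G=\Spin(2n+2)$ with $n\geq2$, so that $h=2n$. Part (2) is inherited from the factor
$\Spin(2n+1)$. We have $2h-2\geq2n+2$ and $e\geq n$. By Theorem~\ref{thm:spheres}(1), the
$p^e$--th power map on $\Omega^{2h-2}S^{2n+1}$ is null homotopic and
$\exp_p(S^{2n+1})\leq e$. Parts (1) and (3) follow.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma~\ref{lem:omega}, the number $f$ is the one in Proposition~\ref{prop:isogeny},
which gives the factorization. The estimate for $f$ follows from the same lemma and
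$\nu((n-1)!)<n/(p-1)$.

Suppose that the $p^a$--th power map on $\Omega\SU(n)$ factors through
$\prod_{i=2}^n\Omega S^{2i-1}$. Loop the factorization $2n-1$ more times. By
Theorem~\ref{thm:spheres}(1), the $p^{a+n-1}$--th power map on $\Omega^{2n}\SU(n)$ is then
null homotopic. Proposition~\ref{prop:lowerSU} gives $a\geq\nu((n-1)!)$.
\end{proof}

\section{Exponents at the prime two}\label{sec:two}

In this section $p=2$ and $\ell=5$. The unitary and symplectic groups are covered by
Theorem~\ref{thm:sum}.

\begin{proof}[Proof of Theorem C(1)]
Take $k=2h$ and $N=8^h(h-1)!$. Since $\nu(N)\leq4h$, it suffices to show that the $N$--th
power map is null homotopic.

For $G=\SU(n)$ use characteristic maps of degree $d_i=4\,(i-1)!$. Then
$\nu(N/d_i)\geq3n-2$. By Lemma~\ref{lem:omega}, $\nu(\alpha_i)\leq3(i-2)$ and
$\nu(\beta_i)\leq3(n-i)$. So \eqref{eq:integral} holds, and
\[
\nu(N/d_i\beta_i)\geq3i-2\geq2(i-1).
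\]
By Theorem~\ref{thm:spheres}(2) with $m=i-1$, every summand in Theorem~\ref{thm:sum} is
null homotopic.

For $G=\Sp(n)$ use $d_i=4\,(2i-1)!$, so that $\nu(N/d_i)\geq6n-2$. The weights are
$25^i$, and $\nu(25^j-1)=3+\nu(j)$. Hence $\nu(\alpha_i)\leq4(i-1)$ and
$\nu(\beta_i)\leq4(n-i)$. Again \eqref{eq:integral} holds, and
\[
\nu(N/d_i\beta_i)\geq2n+4i-2\geq2(2i-1).
\]
By Theorem~\ref{thm:spheres}(2) with $m=2i-1$, every summand is null homotopic.

In both cases $2^{4h}$ annihilates $\pi_t(G)$ for $t\geq2h$. The lower homotopy groups are
stable, and by Bott periodicity their torsion has order at most $2$.
\end{proof}

For the orthogonal groups, even spheres occur and the weights are repeated. The proof
requires a version of the interpolation argument which allows multiplicities.

\begin{lem}\label{lem:multiple}
Let $\Lambda$ be a finite set of integers. Suppose that
\[
\nu\Bigl(\prod_{\lambda'\in\Lambda,\ \lambda'\neq\lambda}(\lambda-\lambda')\Bigr)\leq d
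\qquad\text{for all }\lambda\in\Lambda .
\]
Let $A$ be an $R[x]$--module with a finite filtration by submodules. Assume that each
quotient of the filtration is annihilated by $p^b$ and by $x-\lambda$ for some
$\lambda\in\Lambda$, and that each $\lambda$ is used for at most $\mu$ quotients. Then
$p^{\mu b+(2\mu-1)d}$ annihilates $A$.
\end{lem}

\begin{proof}
Put $Q_\lambda(x)=\prod_{\lambda'\neq\lambda}(x-\lambda')$. Write
$p^{\mu b}Q_\lambda^\mu$ as the product of $\mu$ copies of $p^b$ and $\mu$ copies of each
$x-\lambda'$. To the quotients of the filtration we can assign different factors of this
product, each annihilating its quotient. So $p^{\mu b}Q_\lambda^\mu$ annihilates $A$.

Let $U_\lambda\in\Q[x]$ be the Taylor polynomial of degree $\mu-1$ at $\lambda$ of
\[
Q_\lambda(x)^{-\mu}=Q_\lambda(\lambda)^{-\mu}\prod_{\lambda'\neq\lambda}
\Bigl(1+\frac{x-\lambda}{\lambda-\lambda'}\Bigr)^{-\mu}.
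\]
The numbers $Q_\lambda(\lambda)$ and $\lambda-\lambda'$ have valuation at most $d$, so
$p^{(2\mu-1)d}U_\lambda\in R[x]$. The polynomial $\sum_\lambda U_\lambda Q_\lambda^\mu$ has
degree less than $\mu|\Lambda|$ and is congruent to $1$ modulo each $(x-\lambda)^\mu$.
Hence it equals $1$. Multiplying by $p^{\mu b+(2\mu-1)d}$ expresses this number as an
$R[x]$--linear combination of the elements $p^{\mu b}Q_\lambda^\mu$.
\end{proof}

\begin{proof}[Proof of Theorem C(2)]
Let $k=2n$ and $A=[K,\Omega^k\SO(n)]$, with $x$ acting as $\psi$. Filter $A$ by the images
of the groups $[K,\Omega^k\SO(t+1)]$. By Proposition~\ref{prop:examples}(3), the $t$--th
quotient is a subquotient of $[K,\Omega^kS^t]$, on which $x$ acts through the map of degree
$5^{\lceil t/2\rceil}$. Here $1\leq t\leq n-1$.

If $t=2i$, James's fibration $S^{2i-1}\to\Omega S^{2i}\to\Omega S^{4i-1}$ gives an exact
sequence
\[
[K,\Omega^{k-1}S^{2i-1}]\lra[K,\Omega^kS^{2i}]\lra[K,\Omega^kS^{4i-1}].
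\]
The suspension and the James--Hopf map are natural in $S^{2i-1}$. So the map $[5^i]$ in the
middle is compatible with $[5^i]$ on the left and with $[5^{2i}]$ on the right. We use this
sequence to split the $t$--th quotient into two.

Each quotient of the refined filtration is now a subquotient of $[K,\Omega^kS^{2a-1}]$ or
$[K,\Omega^{k-1}S^{2a-1}]$, for some $a$ with $1\leq a\leq n-1$. On it $x$ acts as $5^a$, by
Lemma~\ref{lem:degree}, and it is annihilated by $4^{a-1}$, by
Theorem~\ref{thm:spheres}(2). A given $a$ occurs at most three times, namely for $t=2a-1$,
for $t=2a$, and for $t=a$ when $a$ is even.

Take $\Lambda=\{5^a\mid1\leq a\leq n-1\}$. By Lemma~\ref{lem:omega},
\[
\nu\Bigl(\prod_{a'\neq a}(5^a-5^{a'})\Bigr)=\omega(a-1)+\omega(n-1-a)\leq3n .
\]
So Lemma~\ref{lem:multiple} applies with $\mu=3$, $b=2n$ and $d=3n$, and $2^{21n}$
annihilates $A$. Taking $K=\Omega^k\SO(n)$ and the class of the identity map finishes the
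proof.
\end{proof}

\end{document}
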